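\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\argmin}{\mathop{\rm argmin}}
\newcommand{\vep}{\varepsilon}
\newcommand{\thetahat}{\widehat\theta}
\newcommand{\betahat}{\widehat\beta}
\newcommand{\That}{\widehat T}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The information about one coefficient in high dimensional regression:\\ effective dimension and an all-or-nothing law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
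We determine how much a restriction on the nuisance parameter is worth for inference on one regression coefficient. The design is Gaussian with unknown covariance, and the number $p$ of controls is proportional to the sample size $n$. To every symmetric convex nuisance class we attach an effective dimension $d$, and we show that, away from a critical scale, the efficiency bound is exactly that of $(n-d)_+$ observations with known nuisance. For classes that are invariant under permuting and shrinking coordinates, convex or not, we prove an all-or-nothing law: the effective sample size is $n$ if the capped $\ell_1$ size of the class is $o(\sqrt n)$, and $(n-p)_+$ if this size is of larger order than $\sqrt n$. Thus, when $\lim p/n<1$, sparsity $s=o(\sqrt n)$ gives full efficiency, whereas for $s\gg\sqrt n$ no valid procedure improves asymptotically on ordinary least squares. With $m$ rows of the design, $n$ of them labeled, the effective sample size for $\sqrt n\ll s\ll n$ is $n(1-p/m)_+$. The lower bounds hold even if the covariance is known up to an arbitrarily small fixed error in operator norm.
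\end{abstract}

\section{Introduction}

Confidence intervals for a single coefficient in a high dimensional linear model are usually built by de-biasing the Lasso \cite{ZZ14,vdG14,JM14} or by double selection \cite{BCH14}. The Constrained Lasso (CLasso) of Yang \cite{Yang17} instead imposes a zero-bias constraint while the nuisance parameter is being fitted. The central guarantee for such methods is semiparametric efficiency. If the nuisance parameter is $s$-sparse with $s\log p=o(\sqrt n)$, then, under conditions on the design, they attain the classical Cram\'er--Rao bound; see also \cite{JvdG18,vdG19}. Ordinary least squares (OLS) needs no sparsity, but its variance is larger by the factor $n/(n-p)$. Which of the two should be used when $p<n$ has been debated \cite{WZ23,KMR23}. Behind this debate lies a more basic question: what is the efficiency bound under a given restriction on the nuisance parameter, once that restriction is too weak for the classical theory?

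Existing results do not answer this question when the design covariance is unknown. The lower bound of Cai and Guo \cite{CG17}, of order $n^{-1/2}+s\log p/n$, assumes that $s$ is polynomially smaller than $\sqrt p$. When $p$ is proportional to $n$, it therefore reduces to $n^{-1/2}$. Sparsity almost as large as $n$ can be exploited if the covariance is known or its inverse is sparse \cite{JM18,BZ22}. For a fixed design and a convex restriction, the theory of Donoho \cite{Don94} gives near-optimal linear procedures, which Armstrong, Koles\'ar and Kwon \cite{AKK} develop for regression. Fixed-design optimality does not carry over to random designs, because a procedure may use the randomness of the design to cancel its bias, as the moment estimators of \cite{KV18,CLM24} do. Most recently, Lu \cite{Lu26} found the minimax rate over a Euclidean ball of fixed radius when $p/n$ stays above one, and showed that it is slower than $n^{-1/2}$.

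In this paper we compute the efficiency bound, including its constant, for two large families of nuisance classes in the regime $p/n\to\rho\in(0,\infty)$. For a symmetric convex class, the effective sample size is $(n-d)_+$, where $d$ counts the directions in which the class extends well beyond the scale $n^{-1/2}$ (Theorem~\ref{thm:convex}). The formula is exact unless the class has a positive fraction of directions at exactly this scale, in which case we give two-sided bounds. The optimal interval is valid conditionally on the design. So, away from the critical scale, the randomness of a design with unknown covariance is of no first-order use.

For permutation invariant classes, such as sparse vectors and $\ell_q$ balls, only two values occur away from the critical scale (Theorem~\ref{thm:aon}). Either the restriction is as good as knowing the nuisance parameter, or it is as good as knowing nothing about it. For sparse vectors the dividing line is $s\asymp\sqrt n$, without a logarithmic factor. In particular, the assumption that only $n^{0.51}$ of $n/2$ controls are active permits no asymptotic improvement on OLS. Theorem~\ref{thm:unlabeled} shows how unlabeled data restore the value of such an assumption.

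The lower bounds rest on a conjugate prior for the design covariance. Under this prior, a nuisance parameter of size $n^{-1/2}$ imitates the entire projection of the regressor of interest on the controls. The construction approximates the function $1/x$, an idea that appears in the work on unknown covariance in \cite{VG18,KV18,CLM24,Lu26}. We then move the prior into the nuisance class. For convex classes this uses a structure lemma, which says that a symmetric convex set behaves like a subspace at every non-critical scale. For sparse classes it uses Maurey's sampling argument \cite{Pis81} and the second moment method \cite{IS03}.

Section~\ref{sec:setup} defines the information and the effective dimension, and describes the estimators. Section~\ref{sec:theory} states the results, and Section~\ref{sec:examples} applies them to familiar classes. All proofs are in Section~\ref{sec:proofs}. Section~\ref{sec:discussion} lists what remains open.

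\section{Information and effective dimension}\label{sec:setup}

Section~\ref{sec:motivation} formulates the problem and introduces two measures of the size of a nuisance class. Section~\ref{sec:methods} gives the procedures, and Section~\ref{sec:relation} relates them to earlier ones.

\subsection{Motivation}\label{sec:motivation}

We observe $Y,X\in\R^n$ and $Z\in\R^{n\times p}$ satisfying
\begin{equation}\label{eq:model}
Y=X\theta+Z\gamma+w,\qquad X=Z\alpha+\eta .
\end{equation}
The rows of $Z$ are i.i.d.\ $\N(0,\Sigma)$, the vectors $w$ and $\eta$ are $\N(0,I_n)$, and $Z,w,\eta$ are independent. Other fixed noise levels reduce to this case by rescaling. The target is the scalar $\theta$. Throughout, $p/n\to\rho\in(0,\infty)$.

Fix any $\kappa>1$ and $A>0$. For a nonempty class $\Gamma=\Gamma_n\subset\R^p$, the parameter space is
\[
\Theta(\Gamma)=\big\{(\theta,\gamma,\alpha,\Sigma):\ \theta\in\R,\ \gamma\in\Gamma,\ \|\alpha\|\le A,\ \kappa^{-1}I\preceq\Sigma\preceq\kappa I\big\}.
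\]
Here $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix. Define
\[
R_n(t)=\inf_{\thetahat}\ \sup_{\Theta(\Gamma)}\ \Pb\big(\sqrt n\,|\thetahat-\theta|>t\big),\qquad t>0,
\]
where the infimum is over all estimators. We say that \emph{the information is $\iota$} if
\[
R_n(t)\to2\Phi(-t\sqrt\iota)\qquad\text{for every }t>0,
\]
with $\Phi$ the standard normal distribution function. Then $n\iota$ is the effective sample size. The classical Cram\'er--Rao bound corresponds to $\iota=1$, and OLS to $\iota=1-\rho$. If $\iota=0$, no estimator is uniformly root-$n$ consistent.

When $\Gamma$ is a subspace of dimension $d<n$, least squares on that subspace has effective sample size $n-d$. We want a notion of dimension that plays this role for other classes. Let $g\sim\N(0,I_p)$. The vector $g/n$ has length of order $n^{-1/2}$, which is the size of a nuisance perturbation that competes with a root-$n$ change in $\theta$. For a closed convex class with $\Gamma=-\Gamma$, which we call \emph{symmetric convex}, put
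\begin{equation}\label{eq:dn}
d_n(u)=p-\E\dist^2(g,\,un\Gamma),\qquad u>0 .
\end{equation}
This is nondecreasing in $u$ and lies in $[0,p]$. For a subspace it equals the dimension, and for a convex cone the same formula gives the statistical dimension of \cite{ALMT14}. The lower and upper effective dimensions per observation are
\[
\delta_-=\lim_{u\downarrow0}\ \liminf_{n\to\infty}\frac{d_n(u)}n,\qquad
\delta_+=\lim_{u\uparrow\infty}\ \limsup_{n\to\infty}\frac{d_n(u)}n .
\]
We call $\Gamma$ \emph{non-critical} if $\delta_-=\delta_+$.

Sparse classes are not convex and need another measure. We call $\Gamma$ \emph{exchangeable} if it is closed under permuting coordinates and under multiplying individual coordinates by numbers in $[-1,1]$. Its \emph{capped $\ell_1$ size} is
\[
s_n=\sup_{\gamma\in\Gamma}\ \sum_{j=1}^p\min\big(\sqrt n\,|\gamma_j|,\,1\big).
\]
This is the sparsity measure of Zhang and Zhang \cite{ZZ14}, capped at $n^{-1/2}$ rather than $\sqrt{\log p/n}$. For the class of $s$-sparse vectors, $s_n=s$.

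\subsection{Methods}\label{sec:methods}

\paragraph{Convex classes.} Given $u>0$, let $\widehat X$ be the projection of $X$ on the closure of $\{Za:\ a\in u\sqrt n\,\Gamma\}$. Put
\begin{equation}\label{eq:est}
v=X-\widehat X,\qquad \thetahat=\frac{v^TY}{v^TX},\qquad B=\frac{v^T\widehat X}{u\sqrt n\ v^TX},
\end{equation}
and set $\thetahat=0$ if $v=0$. The projection inequality and symmetry give $|v^TZa|\le v^T\widehat X$ for all $a\in u\sqrt n\,\Gamma$. Hence $v^TX\ge\|v\|^2$. Also $v^T\widehat X\le\|v+\widehat X\|^2/4=\|X\|^2/4$. Conditionally on the design, $\thetahat-\theta$ is therefore normal, with
\begin{equation}\label{eq:biasvar}
|\text{mean}|\le B\le\frac{\|X\|^2}{4u\sqrt n\,\|v\|^2},\qquad
\text{standard deviation}=\frac{\|v\|}{v^TX}\le\frac1{\|v\|}.
\end{equation}

\paragraph{Exchangeable classes.} Set aside $\lceil\vep n\rceil$ observations, for a small $\vep>0$. On these observations, with $U=(X,Z)$ and $\beta=(\theta,\gamma^T)^T$, compute a Lasso
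\begin{equation}\label{eq:lasso}
\betahat\in\argmin_{b\in\R^{p+1}}\Big\{\tfrac12\|Y-Ub\|^2+\Lambda_n\sqrt n\,\|b\|_1\Big\},
\end{equation}
where $\Lambda_n\to\infty$ slowly. This penalty may be much smaller than the usual one, which has $\Lambda_n\asymp\sqrt{\log p}$. Let $\That$ be the set of selected controls. On the remaining observations, apply \eqref{eq:est} to the convex class $\{\gamma:\|\gamma_{\That^c}\|_1\le r_n\}$, where $r_n\to0$ slowly.

\subsection{Relation with the CLasso and with minimax linear estimators}\label{sec:relation}

The CLasso \cite{Yang17} solves $(X-Z\widehat\alpha)^T(Y-X\theta-Z\gamma)=0$ together with a Lasso equation for $\gamma$, where $\widehat\alpha$ is a nodewise Lasso. Estimator \eqref{eq:est} solves the same zero-bias constraint with $\gamma=0$, and with a nodewise regression constrained by a dilate of $\Gamma$. It is the minimax linear estimator of \cite{Don94}, in the form derived in \cite{AKK}, and we claim no novelty for it. What is new is the evaluation of its variance and the proof that no other procedure does better.

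Small nodewise penalties were used in \cite{SS22} to weaken the sparsity condition to $s=o(\sqrt{n/\log p})$. Screening by \eqref{eq:lasso} removes the remaining logarithm when $p\asymp n$.

\section{Theory}\label{sec:theory}

We treat convex classes in Section~\ref{sec:convex}, exchangeable classes in Section~\ref{sec:aon} and unlabeled data in Section~\ref{sec:unlabeled}. Section~\ref{sec:ci} draws the consequences for intervals and tests.

\subsection{Each effective nuisance parameter costs one observation}\label{sec:convex}

\begin{theorem}\label{thm:convex}
For every sequence of symmetric convex classes and every $t>0$,
\[
2\Phi\big(-t\sqrt{(1-\delta_-)_+}\big)\ \le\ \liminf_{n\to\infty}R_n(t)\ \le\ \limsup_{n\to\infty}R_n(t)\ \le\ 2\Phi\big(-t\sqrt{(1-\delta_+)_+}\big).
\]
If $\delta_+<1$, estimator \eqref{eq:est} achieves the upper bound when $u=u_n\to\infty$ slowly enough. In particular, if $\delta_-=\delta_+=\delta$, the information is $(1-\delta)_+$.
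\end{theorem}

\noindent The bounds do not involve $\kappa$ or $A$. Knowing the covariance of $(X,Z)$ up to a small fixed error in operator norm is thus no better, to first order, than knowing only that it is well conditioned. Exact knowledge is different, since it permits root-$n$ estimation over bounded classes for every $\rho$ \cite{CLM24}.

Non-criticality is the typical situation in the following sense. The function $d_n$ is monotone and bounded by $p$. So among any number of disjoint ranges of $u$, however wide, at most $p/(\vep n)$ can carry an increase larger than $\vep n$.

Symmetry of the class rules out intermediate values of $\delta$.

\begin{corollary}\label{cor:irreducible}
Let $\Gamma$ be symmetric convex and non-critical. Suppose it is invariant under a group of orthogonal matrices whose only invariant subspaces are $\{0\}$ and $\R^p$. Then the information is either $1$ or $(1-\rho)_+$.
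\end{corollary}

\subsection{An all-or-nothing law}\label{sec:aon}

For exchangeable classes the same dichotomy holds without convexity, and a single number decides between the two cases.

\begin{theorem}\label{thm:aon}
Let $\Gamma$ be exchangeable, with capped $\ell_1$ size $s_n$.
\begin{enumerate}
\item[(i)] If $s_n/\sqrt n\to0$, the information is $1$.
\item[(ii)] If $s_n/\sqrt n\to\infty$, the information is $(1-\rho)_+$. When $\rho<1$, OLS attains it.
\end{enumerate}
\end{theorem}

\noindent Part (i) places no sparsity or $\ell_1$ condition on $\alpha$. In part (ii), the nuisance parameter can be very easy to estimate. For $s=n^{0.51}$ the Lasso has squared error of order $n^{-0.49}\log n$, and yet this accuracy does not help with $\theta$.

\subsection{The value of unlabeled data}\label{sec:unlabeled}

Suppose now that $(X,Z)$ has $m\ge n$ rows, and that $Y$ is observed on the first $n$ of them. Let $m/n\to\nu\in[1,\infty)$, and define $R_n(t)$ and the information as before.

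\begin{theorem}\label{thm:unlabeled}
Let $\Gamma$ be exchangeable, with $s_n/\sqrt n\to\infty$ and $s_n/n\to0$. Then the information is $(1-\rho/\nu)_+$.
\end{theorem}

\noindent The effective sample size is $n(1-p/m)_+$. It rises from the OLS value at $m=n$ towards the known-covariance value $n$ of \cite{JM18,BZ22} as $m/n$ grows. Root-$n$ inference is possible exactly when $\lim m/p>1$.

\subsection{Confidence intervals and hypothesis testing}\label{sec:ci}

\paragraph{Confidence intervals.} Fix $z>0$. For a symmetric convex class, \eqref{eq:biasvar} shows that
\[
\thetahat\ \pm\ \Big(z\,\frac{\|v\|}{v^TX}+B\Big)
\]
has coverage at least $1-2\Phi(-z)$, conditionally on the design and in finite samples. (Report $\R$ if $v=0$.) If $\delta_-=\delta_+=\delta<1$, the proof of Theorem~\ref{thm:convex} bounds its half-length by $(z+o_P(1))/\sqrt{n(1-\delta)}$. Applying the lower bound to the midpoint of an interval shows that this constant cannot be reduced. This holds even among intervals whose coverage is only asymptotic and unconditional.

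\paragraph{Hypothesis testing.} One might hope to gain power at least when the true $\gamma$ is very sparse. This is not possible uniformly over the design parameters.

\begin{corollary}\label{cor:test}
Let $\bar\iota$ be $(1-\delta_-)_+$ in the setting of Theorem~\ref{thm:convex}, $(1-\rho)_+$ in that of Theorem~\ref{thm:aon}(ii), and $(1-\rho/\nu)_+$ in that of Theorem~\ref{thm:unlabeled}. Let $\psi_n$ be tests of $\theta=0$ whose size over $\Theta(\Gamma)$ is at most $\Phi(-z)+o(1)$. Then for every $h>0$,
\[
\limsup_{n\to\infty}\ \inf_{\alpha,\Sigma}\ \E_{\theta=h/\sqrt n,\ \gamma=0,\ \alpha,\ \Sigma}\,[\psi_n]\ \le\ \Phi\big(h\sqrt{\bar\iota}-z\big),
\]
where the infimum is over the pairs $(\alpha,\Sigma)$ allowed in $\Theta(\Gamma)$.
\end{corollary}

\noindent When $\rho<1$ and $s\gg\sqrt n$, the right side is the limiting power of the ordinary one-sided $t$-test.

\section{Examples}\label{sec:examples}

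Table~\ref{tab:examples} lists the critical sizes of several classes.

\begin{table}[ht]
\centering
\begin{tabular}{lcc}
\toprule
Class & Information $1$ & Information $(1-\rho)_+$\\
\midrule
$\|\gamma\|_0\le s$ & $s\ll n^{1/2}$ & $s\gg n^{1/2}$\\
$\|\gamma\|_q\le r$, \ $0<q\le1$ & $r\ll n^{(1-q)/(2q)}$ & $r\gg n^{(1-q)/(2q)}$\\
$\|\gamma\|_q\le r$, \ $1\le q\le\infty$ & $r\ll n^{1/q-1}$ & $r\gg n^{1/q-1}$\\
$\sqrt p\times\sqrt p$ matrices of nuclear norm $\le r$ & $r\ll n^{-1/4}$ & $r\gg n^{-1/4}$\\
\bottomrule
\end{tabular}
\caption{The all-or-nothing law for some nuisance classes.}\label{tab:examples}
\end{table}

The first three rows follow from Theorem~\ref{thm:aon}. For $q\le1$, the size $s_n$ lies between $\min\{p,\lfloor(\sqrt n\,r)^q\rfloor\}$ and $(\sqrt n\,r)^q$. For $q\ge1$, it equals $\min\{p,\sqrt n\,rp^{1-1/q}\}$.

The last row follows from Theorem~\ref{thm:convex}. The class contains a Euclidean ball of radius $rp^{-1/4}$, so $\delta_-=\rho$ if $r\gg n^{-1/4}$. Conversely, viewing $g$ as a matrix, $d_n(u)\le2unr\,\E\|g\|=O(nrp^{1/4})$, so $\delta_+=0$ if $r\ll n^{-1/4}$.

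Intermediate values occur for ellipsoids. Suppose that $d$ semi-axes are uniformly of larger order than $n^{-1/2}$, possibly infinite, and that the others are uniformly of smaller order. If $d/n$ converges, then $\delta_-=\delta_+=\lim d/n$, and the effective sample size is $(n-d)_+$.

\section{Proofs}\label{sec:proofs}

We write ``whp'' for ``with probability tending to one''. In upper bounds, all probabilistic statements are uniform over the parameter space. The constants $c,C$ do not depend on $n$. We write $P_E$ for the orthogonal projection on a subspace $E$. We use the following facts.

\begin{itemize}
\item[(F1)] \cite{DS01} The singular values of an $N\times k$ standard Gaussian matrix, $k\le N$, lie within $\sqrt k+x$ of $\sqrt N$ with probability at least $1-2e^{-x^2/2}$.

\item[(F2)] \cite{And55} If $\eta$ is centered Gaussian and $\mathcal B$ is symmetric and convex, then $\Pb(\eta+x\in\mathcal B)\le\Pb(\eta\in\mathcal B)$ for every $x$.

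\item[(F3)] \cite{Gor88,TOH15} Let $G\in\R^{n\times q}$, $g'\in\R^n$ and $g''\in\R^q$ be independent and standard Gaussian. For $\mathcal X\subset\R^q$ and $y\in\R$,
\[
\Pb\Big(\inf_{x\in\mathcal X}\|Gx\|<y\Big)\le2\,\Pb\Big(\inf_{x\in\mathcal X}\big\{\|g'\|\|x\|-\langle g'',x\rangle\big\}\le y\Big).
\]
The references treat compact $\mathcal X$. The general case follows by taking the closure and exhausting it with compact sets.

\item[(F4)] Let $J\in\R^{n\times m}$ select the first $n$ coordinates. Let $H$ be the projection on a uniformly distributed $d$-dimensional subspace of $\R^m$, independent of $\eta\sim\N(0,I_m)$. Then $\|J(I-H)\eta\|^2$ and $\langle J\eta,J(I-H)\eta\rangle$ both equal $n(1-d/m)+O_P(\sqrt n)$.
\end{itemize}
For (F4), note that given $H$ both quadratic forms have mean $\sum_{i\le n}(1-H_{ii})$ and variance at most $2n$. Each $H_{ii}$ has a beta law with mean $d/m$ and variance at most $1/m$.

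\subsection{Proof of Theorem~\ref{thm:convex}}\label{sec:proofconvex}

We need two results, whose proofs are at the end of the section. The first says that a convex set whose Gaussian distance is insensitive to doubling behaves like a subspace.

\begin{lemma}\label{lem:subspace}
Let $K=K_n\subset\R^p$ be symmetric convex, with $\E\dist^2(g,K)-\E\dist^2(g,2K)=o(n)$. Let $\Pi$ be the projection on $K$, and put $\varphi(x)=\sup\{\langle x,a\rangle:\ a\in K,\ \|a\|\le\sqrt n\}$. There are subspaces $E=E_n$ such that
\[
\E\|\Pi(g)-P_Eg\|^2=o(n),\qquad \E\varphi(P_{E^\perp}g)=o(n),\qquad \dim E=p-\E\dist^2(g,K)+o(n).
\]
Every orthogonal matrix that preserves $K$ also preserves $E$.
\end{lemma}

The second gives the least favourable prior. We state it with $m\ge n$ design rows, where $m/n\to\nu\in[1,\infty)$. The supervised case is $m=n$.

\begin{proposition}\label{prop:prior}
Let $F=F_n\subset\R^p$ be subspaces with $\dim F/m\to\delta_0\in(0,1)$, and let $\vep>0$. There is a random triple $(\Sigma,\alpha,b)$ with the following properties.
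\begin{enumerate}
\item[(a)] Whp, $\kappa^{-1}I\preceq\Sigma\preceq I$, $\|\alpha\|\le A$ and $\|b\|\le C$. The vector $b$ lies in $F$, and its law is invariant under orthogonal maps of $F$.
\item[(b)] There is a function $e=e(X,Z)\in\R^n$ with $\|e\|^2\le n(1-\delta_0+\vep)$ whp, such that the following holds for each fixed $h\in\R$. Let $Q_h$ be the law under which $(X,Z)$ is drawn from the mixture over $(\Sigma,\alpha)$ and
\[
Y\mid X,Z\ \sim\ \N(he/\sqrt n,\ I_n).
\]
If $\theta=h/\sqrt n$ and $\gamma=-hb/\sqrt n$, then the mixture law of the data is within $o(1)$ of $Q_h$ in total variation.
\end{enumerate}
\end{proposition}

\paragraph{From the prior to a lower bound.} Suppose that the following condition holds.
\begin{quote}
($*$) For each $h$, the vector $-hb/\sqrt n$ can be replaced by a vector $\gamma$, drawn using only $(h,b)$, such that $\gamma\in\Gamma$ whp and the resulting mixture law $P_h$ satisfies $\TV(P_h,Q_h)\to0$.
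\end{quote}
Draw $h\sim\N(0,T^2)$. Under $Q_h$, the posterior law of $h$ is normal with variance $(\|e\|^2/n+T^{-2})^{-1}$. Any estimator therefore misses $h$ by more than $t$ with posterior probability at least $2\Phi(-t\sqrt{\|e\|^2/n+T^{-2}})$. By dominated convergence in $h$, replacing $Q_h$ by $P_h$ changes the Bayes risk by $o(1)$, and the parameter lies in $\Theta(\Gamma)$ whp. Letting $n\to\infty$ and then $T\to\infty$ gives
\begin{equation}\label{eq:LB}
\liminf_{n\to\infty}R_n(t)\ge2\Phi\big(-t\sqrt{1-\delta_0+\vep}\big).
\end{equation}
The trivial choice $\Sigma=I$, $\alpha=b=0$, with $e$ the labeled part of $X$, gives the same conclusion with $\delta_0=0$ whenever $0\in\Gamma$.

\paragraph{Lower bound.} It suffices to show that every subsequence has a further subsequence along which the bound holds. So we may assume that $d_n(2^{-k})/n$ converges for every integer $k\ge0$. The limits decrease in $k$ to some $\delta\ge\delta_-$. If $\delta=0$, use the trivial prior.

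Suppose $\delta>0$. Choose $u_n=2^{-k_n}$ with $k_n\to\infty$ so slowly that $d_n(u_n)/n$ and $d_n(2u_n)/n$ both tend to $\delta$. Lemma~\ref{lem:subspace}, applied to $K=u_nn\Gamma$, gives a subspace $E$ with $\dim E/n\to\delta$. Fix $\vep\in(0,1)$ and take a subspace $F\subset E$ with $\dim F/n\to\delta_0:=\min(\delta,1-\vep)$. The distance to $K$ is a convex function, so Jensen's inequality gives
\[
\E\dist(P_Fg,K)\le\E\dist(P_Eg,K)\le\E\|P_Eg-\Pi(g)\|=o(\sqrt n).
\]

Take the prior of Proposition~\ref{prop:prior}. By rotation invariance, $-hb/\sqrt n$ has the law of $\lambda P_Fg/n$ for a random scalar $\lambda=O_P(1)$. Since $u_n\to0$, we have $\lambda K\subset n\Gamma$ whp. Hence
\[
\dist(-hb/\sqrt n,\,\Gamma)=o_P(n^{-1/2}).
\]
Let $\gamma$ be the projection of $-hb/\sqrt n$ on $\Gamma$. As $\|Z\|=O_P(\sqrt n)$, this replacement moves the mean of $Y$ by $o_P(1)$ in Euclidean norm. So ($*$) holds. Apply \eqref{eq:LB} and let $\vep\downarrow0$.

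\paragraph{Upper bound.} There is nothing to prove if $\delta_+\ge1$. Suppose $\delta_+<1$. We claim that for every fixed $u>0$ and $\vep>0$,
\begin{equation}\label{eq:resid}
\|v\|^2\ge n(1-\delta_+-\vep)\qquad\text{whp}.
\end{equation}
Given the claim, a diagonal argument gives $u_n\to\infty$ and $\vep_n\to0$ for which \eqref{eq:resid} still holds. Since $\|X\|^2\le Cn$ whp, \eqref{eq:biasvar} then gives $\sqrt nB=o_P(1)$ and a conditional variance of at most $(1+o_P(1))/\{n(1-\delta_+)\}$. This proves the upper bound.

To prove \eqref{eq:resid}, consider any sequence of parameters. As before, pass to a subsequence and choose $u_n'\to\infty$ so that $d_n(u'_n)/n$ and $d_n(2u'_n)/n$ tend to a common limit $\delta\le\delta_+$. Let $E$ and $\varphi$ be given by Lemma~\ref{lem:subspace} for $K=u'_nn\Gamma$. For large $n$,
\[
\|v\|\ge\inf_{a\in K}\|X-Za/\sqrt n\|.
\]
Given $Z$, the set of vectors within a given distance of $ZK/\sqrt n$ is symmetric and convex. By (F2) we may therefore replace $X=\eta+Z\alpha$ by $\eta$.

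Write $Z=G\Sigma^{1/2}$ with $G$ standard Gaussian. Apply (F3) to the matrix $(\eta,G)$ and the vectors $x=(1,-\Sigma^{1/2}a/\sqrt n)$, $a\in K$. With $y=\|\Sigma^{1/2}a\|/\sqrt n$, it remains to bound from below
\begin{equation}\label{eq:aux}
\|g'\|\sqrt{1+y^2}-|g_0|-|\langle g,\Sigma^{1/2}a\rangle|/\sqrt n,
\end{equation}
where $g'\sim\N(0,I_n)$ and $g_0\sim\N(0,1)$.

Put $E'=\Sigma^{1/2}E$ and $\xi=\Sigma^{1/2}P_{E'^\perp}g$. The Gaussian vector $\xi$ is orthogonal to $E$ and has covariance at most $\kappa P_{E^\perp}$. Since $\varphi$ is a seminorm, Jensen's inequality gives $\E\varphi(\xi)\le\sqrt\kappa\,\E\varphi(P_{E^\perp}g)=o(n)$. Every $a\in K$ can be shrunk within $K$ to norm at most $\sqrt n$, so
\[
|\langle\xi,a\rangle|\le\varphi(\xi)\,(1+\|a\|/\sqrt n)\le\varphi(\xi)\,(1+\sqrt\kappa\,y).
\]
Now $\langle g,\Sigma^{1/2}a\rangle=\langle P_{E'}g,\Sigma^{1/2}a\rangle+\langle\xi,a\rangle$, and $\|P_{E'}g\|^2=\delta n+o_P(n)$. Thus, uniformly in $a\in K$, expression \eqref{eq:aux} is at least
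\[
\sqrt n\,\big\{(1-o_P(1))\sqrt{1+y^2}-\sqrt\delta\,y\big\}\ \ge\ \sqrt n\,\big\{\sqrt{1-\delta}-o_P(1)\big\}.
\]
The last step uses $\min_{y\ge0}\{c\sqrt{1+y^2}-\sqrt\delta\,y\}=\sqrt{c^2-\delta}$ for $c>\sqrt\delta$. This proves \eqref{eq:resid}. \qed

\subsection{Proof of Theorem~\ref{thm:aon}}\label{sec:proofaon}

We use two further lemmas. The first shows that a large exchangeable class can imitate any spread-out vector of size $n^{-1/2}$.

\begin{lemma}\label{lem:maurey}
Let $\Gamma$ be exchangeable with $s_n/\sqrt n\to\infty$. There are numbers $\lambda_n\to0$ and, for each $x\in\R^p$, a random vector $\mu\in\R^p$, with the following property. For fixed $L$ and $C_0$, uniformly over $\|x\|\le L$ and over matrices $M\in\R^{n\times p}$ with $\|M\|\le C_0$, we have $\mu\in\sqrt n\,\Gamma$ whp and
\[
\TV\big(\text{law of }M\mu+w,\ \N(Mx,I_n)\big)\le o(1)+C_0\lambda_n\sqrt p\,\|x\|_4^2 .
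\]
Here $w\sim\N(0,I_n)$ is independent of $\mu$.
\end{lemma}

The second describes the screening step.

\begin{lemma}\label{lem:screen}
Let $\Gamma$ have capped $\ell_1$ size $s_n$, and put $\bar s=s_n+1$. Suppose that $\Lambda_n\to\infty$ and $\Lambda_n^2\bar s=o(n)$. For fixed $\vep\in(0,1)$, the Lasso \eqref{eq:lasso} satisfies
\[
|\That|\le Cn/\Lambda_n^2\ \text{ whp},\qquad \|\betahat-\beta\|=o_P(1),\qquad \|\gamma_{\That^c}\|_1=O_P(\Lambda_n\bar s/\sqrt n).
\]
\end{lemma}

\paragraph{Part (i).} The trivial prior in \eqref{eq:LB} gives $\liminf R_n(t)\ge2\Phi(-t)$.

For the upper bound, choose $\Lambda_n\to\infty$ with $\Lambda_n\bar s=o(\sqrt n)$, and put $r_n=(\Lambda_n\bar s/\sqrt n)^{1/2}\to0$. By Lemma~\ref{lem:screen}, whp we can enlarge $\That$ to a set $T$ of a deterministic size $k_n=o(n)$, and then
\[
\gamma\in\Gamma_T:=\{\gamma:\ \|\gamma_{T^c}\|_1\le r_n\}.
\]
For real $g_j,a_j$ and $x>0$ we have $2g_ja_j-a_j^2\le(|g_j|-x)_+^2+2x|a_j|$. The function \eqref{eq:dn} of the class $\Gamma_T$ therefore satisfies
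\[
d_n(u)=\E\sup_{a\in un\Gamma_T}\big\{2\langle g,a\rangle-\|a\|^2\big\}\le k_n+p\,\E(|g_1|-x)_+^2+2xunr_n .
\]
Letting $n\to\infty$ and then $x\to\infty$ shows that $\delta_+=0$.

The set $T$ is independent of the remaining observations. By permutation symmetry, the maximal risk of \eqref{eq:est} over $\Theta(\Gamma_T)$ is the same for all $T$ of size $k_n$. Theorem~\ref{thm:convex}, applied to the remaining observations, gives $\limsup R_n(t)\le2\Phi(-t\sqrt{1-\vep})$. Let $\vep\downarrow0$.

\paragraph{Part (ii).} We prove the lower bound for general $m$. Fix $\vep\in(0,1)$. Take a coordinate subspace $F$ with $\dim F/m\to\delta_0:=\min(\rho/\nu,1-\vep)$, and the prior of Proposition~\ref{prop:prior}.

Given $b$, let $\gamma=\mu/\sqrt n$, where $\mu$ is the vector of Lemma~\ref{lem:maurey} for $x=-hb$. A uniform unit vector $\omega$ in $F$ has $\E\|\omega\|_4^4\le3/\dim F$. Hence $\sqrt p\,\|x\|_4^2=O_P(1)$. Condition on $(\Sigma,\alpha,b,X,Z)$ and apply the lemma with $M=JZ/\sqrt n$, whose norm is bounded whp. This verifies ($*$). Letting $\vep\downarrow0$ in \eqref{eq:LB} gives
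\begin{equation}\label{eq:LBm}
\liminf_{n\to\infty}R_n(t)\ge2\Phi\big(-t\sqrt{(1-\rho/\nu)_+}\big).
\end{equation}

Now take $m=n$. If $\rho\ge1$, the right side equals one and there is nothing more to prove. If $\rho<1$, the OLS error is conditionally normal with mean zero and variance $1/\|(I-H)X\|^2$, where $H$ projects on the columns of $Z$. Since $\|(I-H)X\|^2\sim\chi^2_{n-p}$, OLS attains the bound. \qed

\subsection{Proof of Theorem~\ref{thm:unlabeled}}

The lower bound is \eqref{eq:LBm}. For the upper bound we may assume $\rho<\nu$. Fix $0<\vep<\min(1,\nu-\rho)$, and choose $\Lambda_n\to\infty$ with $\Lambda_n^2\bar s=o(n)$. Let $\widehat\gamma$ be the nuisance part of the Lasso \eqref{eq:lasso}. Lemma~\ref{lem:screen} gives $\|\widehat\gamma-\gamma\|=o_P(1)$.

Discard the rows used for the Lasso, leaving $m'$ rows of which $n'$ are labeled. Below, all quantities refer to these rows. Let $H$ project on the columns of $Z$, and put
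\[
v=J(I-H)X=J(I-H)\eta,\qquad \thetahat=\frac{v^T(Y-JZ\widehat\gamma)}{v^TJX}.
\]
Then
\[
\thetahat-\theta=\frac{v^Tw+v^TJZ(\gamma-\widehat\gamma)}{v^TJ\eta+v^TJZ\alpha}.
\]
Given $Z$ and $\widehat\gamma$, the vector $v$ is centered Gaussian with covariance at most $I$. Since $\|Z\|=O_P(\sqrt n)$, we get $v^TJZ(\gamma-\widehat\gamma)=o_P(\sqrt n)$ and $v^TJZ\alpha=O_P(\sqrt n)$. By (F4), both $\|v\|^2$ and $v^TJ\eta$ equal $n'(1-p/m')+O_P(\sqrt n)$. Finally, $v^Tw/\|v\|$ is standard normal. So $\sqrt n(\thetahat-\theta)$ is asymptotically centered normal, with inverse variance
\[
(1-\vep)\Big(1-\frac{\rho}{\nu-\vep}\Big).
\]
Let $\vep\downarrow0$. \qed

\subsection{Proofs of Corollaries~\ref{cor:irreducible} and \ref{cor:test}}

For Corollary~\ref{cor:irreducible}, non-criticality gives $d_n(u)/n\to\delta$ for every $u$. Lemma~\ref{lem:subspace} with $K=n\Gamma$ gives invariant subspaces with $\dim E/n\to\delta$. Each of them is $\{0\}$ or $\R^p$, so $\delta\in\{0,\rho\}$. Apply Theorem~\ref{thm:convex}.

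For Corollary~\ref{cor:test}, use the laws $P_h$ constructed in Sections~\ref{sec:proofconvex} and \ref{sec:proofaon}, along subsequences where needed. For any $\vep'>0$ they can be chosen so that $\|e\|^2\le n(\bar\iota+\vep')$ whp. Under $P_0$ we have $\gamma=0$.

Add $hJX/\sqrt n$ to $Y$. This turns $P_{-h}$ into a mixture of null distributions, up to an event of probability $o(1)$. It turns $P_0$ into a mixture of distributions with $\theta=h/\sqrt n$ and $\gamma=0$. Up to $o(1)$ in total variation, we are therefore testing $Q_{-h}$ against $Q_0$.

Given the design, these are two normal laws whose means are $h\|e\|/\sqrt n$ apart. By the Neyman--Pearson lemma, a test with conditional size $x$ has conditional power at most $\Phi(\Phi^{-1}(x)+h\sqrt{\bar\iota+\vep'})$, whp. This function of $x$ is concave and increasing. Average over the design by Jensen's inequality, and let $\vep'\downarrow0$. \qed

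\subsection{Proof of Proposition~\ref{prop:prior}}

We let $\alpha$ and $b$ lie in $F$, and let $\Sigma$ preserve $F$ and equal the identity on $F^\perp$. The components of $Z$ along $F^\perp$ are then independent of everything else and can be ignored. So assume $Z\in\R^{m\times d}$, where $d=\dim F$. Let $\vep_1\in(0,1)$ be a small constant, to be fixed below.

\paragraph{A rational approximation.} Put $\mathcal I=[(1-\sqrt{\delta_0})^2/4,\ 5]$. By Weierstrass' theorem there is a polynomial $q$, of degree less than some $k$, with $|xq(x)-1|\le\vep_1/2$ on $\mathcal I$. For distinct $\tau_1,\dots,\tau_k>0$, partial fractions give real numbers $c_j$ such that
\[
f(x):=\frac{q(x)}{\prod_{j=1}^k(1+\tau_jx)}=\sum_{j=1}^k\frac{c_j}{1+\tau_jx}.
\]
Take the $\tau_j$ so small that
\begin{equation}\label{eq:rational}
|xf(x)-1|\le\vep_1\ \text{ on }\mathcal I,\qquad 2\sum_j\tau_j\le\min(\kappa-1,\,1).
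\end{equation}
Then take $\lambda>0$ so small that $5k\lambda^2\le\vep_1$ and $\sqrt2\,k\lambda\le A$. None of these constants depends on $n$.

\paragraph{The prior.} Give $Z$ and vectors $a_1,\dots,a_k\in\R^d$ the joint density proportional to
\begin{equation}\label{eq:joint}
\exp\Big\{-\frac12\|Z\|_F^2-\frac12\sum_{j=1}^k\big(m\|a_j\|^2+\tau_j\|Za_j\|^2\big)\Big\}.
\end{equation}
Define
\[
\Sigma=\Big(I+\sum_j\tau_ja_ja_j^T\Big)^{-1},\qquad \alpha=\lambda\sum_ja_j,\qquad b=\lambda^{-1}\sum_jc_ja_j .
\]
Given the $a_j$, the rows of $Z$ are i.i.d.\ $\N(0,\Sigma)$. So the marginal law of the $a_j$ defines a prior on $(\Sigma,\alpha,b)$, and \eqref{eq:joint} is the joint law of this prior and the data $Z$. In the other direction, given $Z$ the $a_j$ are independent, with
\[
a_j\mid Z\ \sim\ \N(0,C_j),\qquad C_j=(mI+\tau_jZ^TZ)^{-1}\preceq m^{-1}I .
\]
Since $d\le m$, it follows that $\max_j\|a_j\|^2\le2$ whp. This gives the bounds in (a), and also $\Sigma\succeq I/2$. Density \eqref{eq:joint} is unchanged by $(Z,a_j)\mapsto(ZO^T,Oa_j)$ for orthogonal $O$, which completes (a).

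The density is also unchanged by $Z\mapsto OZ$, so the column space of $Z$ is uniformly distributed. Let $H$ be the projection on it, and let $S=ZZ^T/m$. By (F1) and $I/2\preceq\Sigma\preceq I$, the nonzero eigenvalues of $S$ lie in $\mathcal I$ whp. From now on we work on this event, which depends only on $Z$.

\paragraph{The conditional law of the response.} We have $ZC_jZ^T=S(I+\tau_jS)^{-1}$. Given $Z$, the vectors $Zb$ and $X=Z\alpha+\eta$ are jointly Gaussian and centered, with
\[
\operatorname{Cov}(Zb,X\mid Z)=Sf(S),\qquad V:=\operatorname{Cov}(X\mid Z)=I+\lambda^2\sum_jS(I+\tau_jS)^{-1}.
\]
Hence $\E[Zb\mid X,Z]=Sf(S)V^{-1}X$. By \eqref{eq:rational}, $\|Sf(S)-H\|\le\vep_1$. Also $I\preceq V\preceq(1+\vep_1)I$. Therefore
\[
\|Sf(S)V^{-1}-H\|\le2\vep_1 .
\]
Define $e=J\big(X-\E[Zb\mid X,Z]\big)$. Since $(I-H)X=(I-H)\eta$, and $\|X\|\le2\sqrt m$ whp, fact (F4) gives
\[
\|e\|\le\|J(I-H)\eta\|+2\vep_1\|X\|\le\sqrt n\,\big\{\sqrt{1-\delta_0}+4\vep_1\sqrt\nu+o_P(1)\big\}.
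\]
For $\vep_1$ small enough, $\|e\|^2\le n(1-\delta_0+\vep)$ whp.

With $\theta=h/\sqrt n$ and $\gamma=-hb/\sqrt n$, the response is $Y=hJ(X-Zb)/\sqrt n+w$. Given $(X,Z)$, it is Gaussian with mean $he/\sqrt n$ and covariance $I_n+h^2W/n$, where
\[
W=\operatorname{Cov}(JZb\mid X,Z)\preceq\operatorname{Cov}(JZb\mid Z)\preceq5\lambda^{-2}\Big(\sum_jc_j^2\Big)I_n .
\]
Its Kullback--Leibler divergence from $\N(he/\sqrt n,I_n)$ is at most $\|h^2W/n\|_F^2/4=O(1/n)$. Pinsker's inequality gives (b). \qed

\subsection{Proof of Lemma~\ref{lem:subspace}}

Write $\Pi=\Pi(g)$ and $r=g-\Pi$. The projection inequality states that
\begin{equation}\label{eq:proj}
\langle r,a\rangle\le\langle r,\Pi\rangle\qquad\text{for all }a\in K .
\end{equation}
In particular $\langle r,\Pi\rangle\ge0$. Also $\E\|\Pi\|^2\le p$. For $\vep\in(0,1)$ we have $(1+\vep)\Pi\in2K$, and so $\dist^2(g,2K)\le\|r-\vep\Pi\|^2$. Taking expectations gives $2\vep\,\E\langle r,\Pi\rangle\le o(n)+\vep^2p$. Since $\vep$ is arbitrary,
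\begin{equation}\label{eq:orth}
\E\langle r,\Pi\rangle=o(n).
\end{equation}

Next we show that $\Pi$ is almost linear. The smoothing step is in the spirit of the $K$-convexity arguments in \cite{Pis89}. The map $\Pi$ is odd, so its Hermite expansion has the form
\[
\Pi=Pg+\sum_{k\ge3}\Pi_k,\qquad P=\E\nabla\Pi(g),
\]
where $\Pi_k$ is the component of degree $k$. A projection on a convex set is the $1$-Lipschitz gradient of a convex function. Hence $P$ is symmetric and $0\preceq P\preceq I$.

Let $g'$ be an independent copy of $g$. For $\vep\in(0,1]$, the vector
\[
\Pi^{\vep}:=\E\big[\Pi(\vep g+\sqrt{1-\vep^2}\,g')\mid g\big]=\vep Pg+\sum_{k\ge3}\vep^k\Pi_k
\]
belongs to $K$ by convexity. Orthogonality of the Hermite components gives
\begin{equation}\label{eq:hermite}
\E\langle r,\Pi^\vep\rangle=\vep\tr(P-P^2)-\sum_{k\ge3}\vep^k\,\E\|\Pi_k\|^2 .
\end{equation}
By \eqref{eq:proj} and \eqref{eq:orth}, the left side is at most $o(n)$. So $\tr(P-P^2)\le o(n)/\vep+\vep^2p$ for every fixed $\vep$, which means that $\tr(P-P^2)=o(n)$. At $\vep=1$ the left side of \eqref{eq:hermite} is nonnegative, and hence
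\[
\E\|\Pi-Pg\|^2\le\tr(P-P^2)=o(n).
\]

Let $E$ be the span of the eigenvectors of $P$ with eigenvalue above $1/2$. Since $\min(x,1-x)^2\le x-x^2$ on $[0,1]$, we have $\|P-P_E\|_F^2=o(n)$. This proves the first assertion. It follows that $\E\|r-P_{E^\perp}g\|^2=o(n)$, which gives the formula for $\dim E$. By \eqref{eq:proj},
\[
\varphi(P_{E^\perp}g)\le\langle r,\Pi\rangle+\sqrt n\,\|r-P_{E^\perp}g\|,
\]
and the right side has expectation $o(n)$. Finally, an orthogonal matrix that preserves $K$ commutes with the map $\Pi$. It therefore commutes with $P$ and preserves $E$. \qed

\subsection{Proof of Lemma~\ref{lem:maurey}}

By exchangeability there is $y\in\sqrt n\,\Gamma$ with $1\ge y_1\ge\dots\ge y_p\ge0$ and $s:=\sum_iy_i\ge s_n/2$. Put $\lambda=\lambda_n=(\sqrt p/s)^{1/2}$. Then $\lambda\to0$, and we may assume $\lambda\le1$. Note that $\lambda s/p=1/(\lambda\sqrt p)$.

Let $x'$ be obtained from $x$ by setting to zero the coordinates with $|x_j|>\lambda s/p$. Then
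\begin{equation}\label{eq:trunc}
\|x-x'\|\le\lambda\sqrt p\,\|x\|_4^2 .
\end{equation}
Take independent indices $I_j$, uniform on $\{1,\dots,p\}$, and independent Bernoulli variables $B_j$ with means $\pi_j=|x_j'|\,p/(\lambda s)\le1$. Define
\[
\mu_j=\lambda\,\operatorname{sign}(x'_j)\,B_j\,y_{I_j}.
\]
The coordinates are independent, with $\E\mu_j=x_j'$, $|\mu_j|\le\lambda$ and $\E\mu_j^2\le\lambda|x'_j|$.

\paragraph{Membership.} We have $p^{-1}\sum_j\pi_j\le L\sqrt p/(\lambda s)=L\lambda$. Let $N_k=\#\{j:\ B_j=1,\ I_j\le k\}$. A union bound over sets of $k+1$ indices gives
\[
\Pb(N_k\ge k+1)\le\frac{(L\lambda k)^{k+1}}{(k+1)!}\le(3L\lambda)^{k+1}.
\]
Summing over $k\ge1$ shows that, whp, $N_k\le k$ for all $k$. On this event the $k$th largest of the $|\mu_j|$ is at most $y_k$, for every $k$. Hence $\mu\in\sqrt n\,\Gamma$.

\paragraph{Total variation.} Let $\mu'$ be an independent copy of $\mu$. The $\chi^2$ divergence of the law of $C_0\mu+g$ from $\N(C_0x',I_p)$ satisfies
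\[
1+\chi^2=\prod_j\E\exp\big\{C_0^2(\mu_j-x_j')(\mu_j'-x_j')\big\}\le\exp\Big\{C_0^4\sum_j\operatorname{Var}(\mu_j)^2\Big\}\le\exp\{C_0^4\lambda^2L^2\}.
\]
The first inequality holds for large $n$. Indeed, each exponent has mean zero and absolute value at most $4C_0^2\lambda^2\le1$, and $\exp(t)\le1+t+t^2$ for $|t|\le1$. Thus $\chi^2\to0$.

Multiply by $M/C_0$ and add independent $\N(0,I-MM^T/C_0^2)$ noise. This maps the two laws to the law of $M\mu+w$ and to $\N(Mx',I_n)$, so these are within $o(1)$ in total variation. By \eqref{eq:trunc}, replacing $x'$ with $x$ costs at most $C_0\lambda\sqrt p\,\|x\|_4^2$. \qed

\subsection{Proof of Lemma~\ref{lem:screen}}

In this proof $U,Y,w$ refer to the $\lceil\vep n\rceil$ pilot observations, constants may depend on $\vep$, and $\Lambda=\Lambda_n$. Let $S$ consist of the index of $\theta$ and the indices with $|\gamma_j|>n^{-1/2}$. We write $\beta_S$ for $\beta$ with the coordinates outside $S$ set to zero. Then
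\[
|S|\le\bar s,\qquad \|\beta_{S^c}\|_1\le\bar s/\sqrt n,\qquad \|\beta_{S^c}\|^2\le\bar s/n .
\]

\paragraph{Properties of the design.} The rows of $U$ are Gaussian, and their covariance has eigenvalues between $\kappa^{-1}(1+A)^{-2}$ and $\kappa(1+A)^2$. By (F1) and a union bound over supports, there is $\vep_0>0$ such that, whp,
\begin{equation}\label{eq:sparseeig}
\|U\|\le C\sqrt n,\qquad \|Ux\|\ge c\sqrt n\,\|x\|\quad\text{whenever }\|x\|_0\le\vep_0n .
\end{equation}
For any $x$, the part of $x$ outside its $\lfloor\vep_0n\rfloor$ largest coordinates has norm at most $C\|x\|_1/\sqrt n$. So \eqref{eq:sparseeig} implies
\begin{equation}\label{eq:RE}
\|Ux\|\ge c\sqrt n\,\|x\|-C\|x\|_1\qquad\text{for all }x .
\end{equation}
We work on this event, together with the whp event that $w$ and $w':=w+U\beta_{S^c}$ both have norm at most $2\sqrt n$.

\paragraph{Size of the selected set.} Put $\widehat r=Y-U\betahat$ and $\Delta=\betahat-\beta_S$, so that $U\Delta=w'-\widehat r$. Comparing the objective at $\betahat$ and at $\beta_S$ gives
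\[
\|\widehat r\|^2-\|w'\|^2\le2\Lambda\sqrt n\,\big(\|\Delta_S\|_1-\|\Delta_{S^c}\|_1\big).
\]
If the bracket is nonpositive, then $\|\widehat r\|\le\|w'\|$. Otherwise $\|\Delta\|_1\le2\sqrt{\bar s}\,\|\Delta\|$. Since $\bar s=o(n)$, inequality \eqref{eq:RE} then gives $\sqrt n\,\|\Delta\|\le C(\|w'\|+\|\widehat r\|)$, and so $\|\widehat r\|\le\|w'\|+C\Lambda\sqrt{\bar s}$. In both cases $\|\widehat r\|\le3\sqrt n$ for large $n$.

The KKT conditions give $|U_j^T\widehat r|=\Lambda\sqrt n$ on the support of $\betahat$. Hence
\[
\|\betahat\|_0\,\Lambda^2n\le\|U\|^2\|\widehat r\|^2\le Cn^2,
\]
which is the first assertion.

\paragraph{Comparison with a Lasso on pure noise.} Let $\widetilde\beta$ be a Lasso solution for the response $w$, with the same penalty, using only the columns outside $S$. Put $\widetilde r=w-U\widetilde\beta$. Since $\|\widetilde r\|\le\|w\|$, the same count gives $\|\widetilde\beta\|_0=o(n)$. Thus $D=\betahat-\beta_S-\widetilde\beta$ has $o(n)$ nonzero coordinates, and
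\[
\widehat r-\widetilde r=U\beta_{S^c}-UD .
\]
For $j\notin S$ we have $D_j=\betahat_j-\widetilde\beta_j$. The two sets of KKT conditions and the monotonicity of the subdifferential of $|\cdot|$ then give $D_jU_j^T(\widehat r-\widetilde r)\ge0$. For $j\in S$ we have $|U_j^T\widehat r|\le\Lambda\sqrt n$. Summing over $j$,
\[
\langle UD,U\beta_{S^c}\rangle-\|UD\|^2\ \ge\ -\|D\|\,\big(\Lambda\sqrt{n\bar s}+\|U_S^T\widetilde r\|\big).
\]

Given $U$, the residual $\widetilde r$ is the projection of $w$ on the symmetric convex set $\{r:\|U_{S^c}^Tr\|_\infty\le\Lambda\sqrt n\}$. It is therefore an odd, $1$-Lipschitz function of $w$. The Gaussian Poincar\'e inequality gives $\E[(U_j^T\widetilde r)^2\mid U]\le\|U_j\|^2$, and hence $\|U_S^T\widetilde r\|=O_P(\sqrt{n\bar s})$. Together with \eqref{eq:sparseeig}, this yields
\[
\|D\|=O_P\big(\Lambda\sqrt{\bar s/n}\big).
\]
If $j\in S$ and $\betahat_j=0$, then $D_j=-\beta_j$. Therefore $\|\gamma_{\That^c}\|_1\le\sqrt{\bar s}\,\|D\|+\|\beta_{S^c}\|_1$, which is the third assertion.

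\paragraph{Consistency.} Put $\zeta_j=(|U_j^Tw|-\Lambda\sqrt n)_+$. The KKT conditions for $\widetilde\beta$ and \eqref{eq:sparseeig} give
\[
c^2n\|\widetilde\beta\|^2\le\|U\widetilde\beta\|^2=\langle\widetilde\beta,U^Tw\rangle-\Lambda\sqrt n\,\|\widetilde\beta\|_1\le\|\widetilde\beta\|\,\|\zeta\| .
\]
Since $\zeta_j^2\le(U_j^Tw)^4/(\Lambda^2n)$, we have $\E\|\zeta\|^2\le Cn^2/\Lambda^2$. So $\|\widetilde\beta\|=O_P(1/\Lambda)$. The second assertion follows from $\betahat-\beta=D+\widetilde\beta-\beta_{S^c}$. \qed

\section{Discussion}\label{sec:discussion}

With an unknown Gaussian design and proportionally many controls, the efficiency bound for one coefficient is governed by a count of parameters. The count is an effective dimension at the scale $n^{-1/2}$. For sparse and other exchangeable classes it jumps from $0$ to $p$. The efficiency of the CLasso and of de-biased estimators is therefore not the first stage of a gradual decline. Once the sparsity passes $\sqrt n$, no method retains any first-order advantage over least squares, unless more is known about the design.

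We have not determined the bound at the critical scale, for example when $s\asymp\sqrt n$ or for an $\ell_1$ ball of fixed radius. For convex classes Theorem~\ref{thm:convex} only brackets it. We expect that it depends on $A$ and $\kappa$ there. Our proofs also use the proportional regime and the Gaussian design. Two natural next steps are to allow $p/n\to\infty$, and to find the right effective dimension for classes that are neither convex nor exchangeable, such as structured sparse models.

\end{document}
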